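\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CP}{\mathbb{CP}^1}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\Jst}{J_{\mathrm{st}}}
\newcommand{\dbar}{\bar\partial}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\wt}{\operatorname{wt}}

\begin{document}

\title{HOMFLYPT counts holomorphic curves without cancellation}
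\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Ekholm and Shende proved that the coefficients of the HOMFLYPT polynomial are signed counts of holomorphic curves in the resolved conifold with boundary on a shifted conormal. We show that all cancellation can be removed from these counts. For every knot there is a tame almost complex structure for which, in all degrees and genera at once, the number of curves is exactly the absolute value of the corresponding coefficient. The same holds for every link, with connected curves and the connected HOMFLYPT polynomial.

The proof is a Whitney trick for holomorphic curves. Two curves with the same topological data and opposite signs can be removed by a change of almost complex structure that leaves the other curves in place and creates no new curve in these classes.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

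\section{Introduction}

Ooguri and Vafa predicted that the HOMFLYPT polynomial of a link counts holomorphic curves in the resolved conifold \cite{OV}. Ekholm and Shende proved this by means of their skein-valued curve count \cite{ES}, and then extended it to all colors \cite{ES2,ES3}. These theorems, like later refinements such as \cite{CKN}, concern signed counts. A nonzero coefficient forces curves to exist, but the formula gives no upper bound on their number. It leaves open whether the link forces further curves, in pairs of opposite sign, as it would if the curves generated a homology theory. We show that in the classes considered in \cite{ES} it does not.

\subsection{Cancelling holomorphic curves}
Here is the mechanism. Suppose that curves $C_0$ and $C_1$ contribute opposite terms. We join them by a family of symplectic surfaces, the \emph{leaves}, which sweep out an embedded $3$-manifold $W$. Near $W$ one can write down a family of almost complex structures in which the two curves meet and disappear. Inserting this model is a large change of $J$, however, and might create curves elsewhere, of any genus.

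We therefore make the change in thinner and thinner neighborhoods of $W$. New curves then converge, as currents, to a cycle which is holomorphic away from $W$ and tangent to the leaves on $W$. Whole leaves are controlled by the model. The danger is a cycle that follows part of a leaf and then departs from $W$. We arrange that $J$ is integrable near $W$ and that $W$ is real analytic and totally real. By reflection, the departure must then take place along a real analytic arc. So we choose leaves that contain no real analytic arc.

\subsection{The Ooguri--Vafa formula}\label{ss:setup}
Let $X$ be the total space of $\mathcal O(-1)^{\oplus2}\to\CP$. Contracting $\CP$ to a point $o$ gives a quadric cone in $\C^4$. We identify $X^\circ=X\setminus\CP$, with the form induced from $\C^4$, with $T^*S^3\setminus S^3$ and its form $\omega=d\lambda$, $\lambda=p\,dq$.

Let $K=K_1\cup\dots\cup K_m\subset S^3$ be an oriented link. Choose disjoint tubes around its components, with coordinates $\theta\in\R/\Z$ and $q\in\R^2$, $|q|<4$, and dual coordinates $\xi,p_1,p_2$. For any $\epsilon_1,\dots,\epsilon_m>0$ the shifted conormal is
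\[
L=L_1\cup\dots\cup L_m,\qquad L_k=\{q=0,\ \xi=\epsilon_k\}\cong S^1\times\R^2 .
\]
Put $E=\sum\epsilon_k$. Area will mean $\omega$-area.

A smooth almost complex structure on $X$ is \emph{admissible} if it is standard near $\CP$, tamed by $\omega$ on $X^\circ$, and cylindrical at infinity. As in \cite{ES}, we think of $\CP$ as having small area. Precisely, pull back an area form from $\CP$ and subtract an exact form to obtain a bounded closed form $\varpi$ vanishing near $L$. Then $L$ is Lagrangian for $\omega+\varepsilon\varpi$, and this form tames a given admissible $J$ on all of $X$ for small $\varepsilon>0$.

For $\varnothing\ne I\subset\{1,\dots,m\}$, a \emph{curve of class $I$} is a holomorphic map from a compact connected bordered Riemann surface to $(X,L)$ whose boundary winds once around $L_k$ for $k\in I$, and zero times for $k\notin I$. Call $J$ \emph{regular} if these curves are embedded, transversely cut out, disjoint from each other and from $\CP$, and meet $L$ only along their boundaries. For links we also ask that no curve of area at most $E$ has negative winding number around any $L_k$.

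Ekholm and Shende attach to a curve $C$ a sign $\sgn(C)$, an integer $d(C)$ equal to twice its homological degree, and a skein weight
\[
\wt(C)=\prod_k a_k^{\operatorname{lk}(C,L_k)}\,\langle\partial C\rangle\in\operatorname{Sk}(L).
\]
Here $a_k$ is the framing variable of $L_k$, and the linking number is defined by a $4$-chain bounding $2L_k$. Let $\Gamma_I\in\operatorname{Sk}(L)$ be the union of the central circles of the $L_k$, $k\in I$. Let $H_I(a,z)$ be the framed HOMFLYPT polynomial of the sublink indexed by $I$, with value $(a-a^{-1})/z$ on the unknot. Its \emph{connected part} $H_I^\circ$ is defined by the sum over set partitions
\[
H_I=\sum_{I=I_1\sqcup\dots\sqcup I_r}H^\circ_{I_1}\cdots H^\circ_{I_r}.
\]
For a knot $H^\circ=H$.

\begin{theorem}[Ekholm--Shende]\label{t:ES}
With the choices of framings and $4$-chains made in \cite{ES}, if $J$ is admissible, regular, and compatible with $\omega$, then
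\begin{equation}\label{e:ES}
\sum_{C\text{ of class }I}\sgn(C)\,a^{d(C)}z^{-\chi(C)}\wt(C)=H_I^\circ(a,z)\,\Gamma_I .
\end{equation}
\end{theorem}

For knots this is \cite[Theorem 1.1]{ES}. It is stated there for generic $J$; by their bare compactness theorem, a regular $J$ has in each order the same count as nearby generic ones. For links, sublinks and arbitrary shifts, it is the connected form of the part of \cite[Theorem 1.2]{ES2} in which each color is empty or a single box, and it rests on \cite{ES3}.

\subsection{The formula without cancellation}
Write $H_I^\circ=\sum c_{I,d,\chi}\,a^dz^{-\chi}$.

\begin{theorem}\label{t:main}
For every oriented link $K$ there is a regular admissible $J$ with the following properties, for all $I$, $d$ and $\chi$ simultaneously.
\begin{enumerate}
\item Every curve of class $I$ has $|I|$ boundary components and skein weight $\Gamma_I$.
\item There are exactly $|c_{I,d,\chi}|$ curves of class $I$ with $d(C)=d$ and $\chi(C)=\chi$. Each has the sign of $c_{I,d,\chi}$.
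\end{enumerate}
In particular, if a coefficient vanishes then the corresponding moduli space is empty.
\end{theorem}

The theorem is optimal: by \eqref{e:ES}, there cannot be fewer curves when (1) holds. For example, a trefoil has $H=(-2a+3a^3-a^5)z^{-1}+(a^3-a)z$, up to conventions. For a suitable $J$, the curves winding once around its conormal are therefore six disks and two curves of genus one.

\begin{remark}
The structure we construct is tame. We do not know whether it can be chosen compatible. We make no claim about curves that wind more than once around a component of $L$.
\end{remark}

\begin{remark}
Theorem \ref{t:main} is analogous to Wecken's theorem on removing fixed points \cite{We}. Births and deaths of embedded curves in generic families are studied in \cite{Ta,IP,BS}. In particular, Ionel and Parker \cite{IP} deform $J$ near an embedded curve while following its contribution to the Gromov--Witten series. Here we must follow the set of curves itself. The use of currents to avoid a genus bound is taken from Doan--Walpuski and Doan--Ionel--Walpuski \cite{DW,DIW}. Cycles directed by cones are due to Sullivan \cite{Su}, and reflection of analytic curves to Alexander \cite{Al1}. The antilinear term in our model is of the kind used in \cite{Ta,LP}.
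\end{remark}

\section{Cycles directed by cones}\label{s:cycles}
In this section we set up a compactness theorem that involves neither the genus nor the derivatives of $J$. We refer to \cite{Fe} for currents and to \cite{Ch} for analytic sets. We will also use the following theorem \cite{HS,Al2}.
\begin{itemize}
\item[(HS)] In a complex manifold, a closed integer rectifiable $2$-current whose tangent planes are complex lines is a locally finite integer combination of analytic curves.
\end{itemize}

\subsection{Almost complex structures}\label{ss:acs}
By a \emph{structure} we mean a continuous $\omega$-tame almost complex structure on $X^\circ$ which agrees with an admissible one outside a compact subset of $X^\circ$.

We interpolate between structures as follows; compare \cite[\S2.5]{MS2}. The endomorphisms $A$ with $\omega(v,Av)>0$ for $v\ne0$ form a convex set, and have no real eigenvalues. Put
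\[
\mathsf r(A)=\frac1\pi\lim_{R\to\infty}\int_{-R}^R(s-A)^{-1}\,ds .
\]
This acts by $\pm i$ on the generalized eigenspaces in the upper and lower half planes, so it is a complex structure. It is tame, since $\omega(u,(s-A)^{-1}u)=\omega(v,Av)$ for $u=(s-A)v$. The \emph{segment} from $J$ to $J'$ is $\mathsf r((1-s)J+sJ')$, $0\le s\le1$. Each of its members preserves every subspace that both $J$ and $J'$ preserve.

Near $L$ we fix a standard structure. The neighborhood
\[
N_k=\{\epsilon_k/2<\xi<\epsilon_k+2E,\ |q_1|<1,\ |q_2|<1\}
\]
of $L_k$ is the product of an annulus and two strips. Reducing $p_1,p_2$ modulo $2E$ turns the strips into annuli. Identify each of the three annuli, preserving area and rotations, with a round sphere minus its poles. This gives an integrable compatible structure $\Jst$ on $N_k$. It has holomorphic coordinates $(\zeta_0,\zeta_1,\zeta_2)\in\C/\Z\times\C^2$ in which $L_k$ is the real locus, $\re\zeta_0=\theta$, and $\im\zeta_0>0$ means $\xi<\epsilon_k$. A curve is \emph{standard} if near each $L_k$ it is either empty or a graph $\{(\zeta,f(\zeta)):\im\zeta\ge0\}$, where $f$ is a holomorphic map to $\C^2$ which is real on $\R/\Z$.

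\subsection{Compactness}
For a structure $J$, let $\cC(J)\subset\Lambda^2TX^\circ$ be the field of convex cones spanned by the bivectors $v\wedge Jv$. A \emph{cone field} is a closed subset $\cC\subset\Lambda^2TX^\circ$ whose fibers are convex cones, on whose nonzero elements $\omega$ is positive, and which equals some $\cC(J)$ outside a compact set. We write $\limsup\cC_i\subset\cC$ if $\cC_i=\cC$ outside a fixed compact set and every accumulation point of a sequence of elements of the $\cC_i$ lies in $\cC$.

\begin{definition}
A \emph{$\cC$-cycle} is an integer rectifiable $2$-current $T$ in $X^\circ\setminus L$, closed there, with $|p|$ bounded on its support, with oriented tangent planes almost everywhere in $\cC$, and with area at most $E$. We write $|T|$ for the closure of its support in $X^\circ\cup\{o\}$. A $\cC(J)$-cycle is called a \emph{$J$-cycle}.
\end{definition}

We measure mass in a conical metric, so that it is comparable to area. Let $\beta_k$ be a function supported over the $k$th tube, equal to $1$ near $L_k$ and to $0$ near $o$. The \emph{winding numbers} of $T$ are $n_k(T)=T(d(\beta_k\,d\theta))$, and $n(T)=(n_1(T),\dots,n_m(T))$. They do not depend on $\beta_k$. By slicing, each is an integral of $d\theta$ over a compact integral $1$-cycle, hence an integer.

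\begin{lemma}\label{l:basic}
Let $T$ be a $\cC$-cycle.
\begin{enumerate}
\item[(a)] If a $1$-form $\psi$ pulls back to zero on $L$ and equals $0$ or $\lambda$ near $o$, then $T(d\psi)=0$.
\item[(b)] The area of $T$ is $\sum\epsilon_kn_k(T)$.
\item[(c)] A ball of radius $r\le r_0$ centered on $|T|$ contains mass at least $cr^2$, where $c,r_0>0$ do not depend on $T$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), subtract from $\psi$ the differential of a function so that $\psi$ vanishes at the points of $L$. Cut off at distance $r$ from $L\cup\{o\}$. Since $|\psi|=O(r)$ there, the error is bounded by a constant times the mass within distance $2r$ of $L\cup\{o\}$, and this tends to zero. Applying (a) to $\lambda-\sum\epsilon_k\beta_k\,d\theta$ gives (b).

For (c), work in a Darboux chart in which $L$ is affine. The action of a loop, or of an arc with ends on $L$, is bounded by a constant times its length squared. By (a) and slicing, the mass $M(r)$ in the ball satisfies $M\le C(M')^2$, which gives the bound. The constants depend only on the charts and on the lower bound for $\omega$ on unit elements of $\cC$. Near $o$, the set $|T|$ is an analytic curve in $\C^4$ by (HS) and the Remmert--Stein theorem, and we use Lelong's bound instead.
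\end{proof}

\begin{lemma}\label{l:compact}
Let $\limsup\cC_i\subset\cC$ and let $T_i$ be $\cC_i$-cycles. Then a subsequence converges to a $\cC$-cycle $T$, with $n(T_i)=n(T)$ and with $|T_i|\to|T|$ in the Hausdorff sense.
\end{lemma}

\begin{proof}
The masses are bounded. By Lemma \ref{l:basic}(c), so are the number and the diameters of the components of $|T_i|$. By (b), each component has a nonzero winding number. A set of bounded diameter which meets $L_k$ far out lies over the $k$th tube and misses $o$, so a cycle in it has $n=0$. Hence the $|T_i|$ lie in a fixed compact set.

The Federer--Fleming theorem gives a limit $T$. View $T_i$ as a measure on the unit sphere bundle of $\Lambda^2TX^\circ$. A limit measure is supported in $\cC$ and has fiberwise barycenter $T$. By convexity $T$ is a $\cC$-cycle. The winding numbers converge, so by (b) no area is lost at $L\cup\{o\}$. Hausdorff convergence now follows from (c).
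\end{proof}

\subsection{Curve lists}
Inequalities between vectors are understood entrywise.

\begin{definition}
A finite set $\cS$ of disjoint, connected, embedded standard curves in $X^\circ$ is the \emph{curve list} of $\cC$ if:
\begin{enumerate}
\item every $\cC$-cycle $T$ has $n(T)\ge0$;
\item the members of $\cS$ are $\cC$-cycles with $n\le1$, and every $\cC$-cycle with $n\le1$ is a sum of members of $\cS$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{l:persist}
Let $\cC$ have curve list $\cS$ and let $\limsup\cC_i\subset\cC$. Suppose that each $C\in\cS$ has a neighborhood in which, for large $i$, it is the only $\cC_i$-cycle with winding numbers $n(C)$. Then $\cC_i$ has curve list $\cS$ for large $i$. The hypothesis holds at $C$ if $\cC_i=\cC$ on a fixed neighborhood of $C$.
\end{lemma}

\begin{proof}
Apply Lemma \ref{l:compact} to a sequence of counterexamples. The winding numbers are eventually those of the limit, so they are nonnegative. If they are at most $1$, the limit is a disjoint union of members $C$ of $\cS$. Then $T_i$ splits into cycles, one near each such $C$ and with winding numbers $n(C)$, and these equal the $C$.
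\end{proof}

In particular, a sufficiently $C^0$-small change of structure, supported in a given compact set that misses the curves, preserves the curve list.

\section{Changing the structure near a curve}\label{s:curve}
Throughout this section $C$ is a connected, embedded, standard $J$-holomorphic curve, and $J$ is smooth near $C$ and equal to $\Jst$ near $\partial C$.

Extend $C$ holomorphically to a slightly larger surface $C^+$. Identify a neighborhood of $C$ with a neighborhood of the zero section in a $J$-complex normal bundle $\pi\colon N\to C^+$. Near the boundary we use $\pi=\zeta_0$ and the fiber coordinate $y=(\zeta_1,\zeta_2)-f(\zeta_0)$, so that $L$ is a real subbundle over $\partial C$. Choose a Hermitian metric and connection on $N$, trivial near the boundary, and regard $\nabla y$ as a $1$-form on the total space. The \emph{normal operator} of $C$ is $Dy=(\nabla y)^{0,1}+Ay$, where $A$ is determined by the first derivatives of $J$ along $C$. It has index zero, and $C$ is transversely cut out exactly when $D$ is invertible.

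The orientation of \cite[Appendix A]{ES} trivializes the determinant lines of the normal operators, continuously under deformations of the surface and the operator. This defines the sign of an invertible operator, and in particular $\sgn(C)$. We use nothing else about the sign conventions, for which see also \cite{Pa}.

\subsection{Rigidity}
Say that $J'$ is \emph{$\delta$-close to $J$ along $C$} if it equals $J$ over $C^+\setminus C$ and all tangent vectors $v$ satisfy
\begin{equation}\label{e:close}
|(J'-J)v|\le\delta|v|,\qquad |\nabla y((J'-J)v)|\le\delta\bigl(|y||v|+|\nabla y(v)|\bigr).
\end{equation}
The condition is pointwise. A change of tubular neighborhood changes $\delta$ by a bounded factor. The inequalities hold if $C$ is $J'$-holomorphic and $J'-J$ is small enough in $C^1$.

\begin{lemma}\label{l:rigid}
If $D$ is invertible, there is $\delta>0$ with the following property. Let $T$ be a $J'$-cycle with $n(T)=n(C)$, supported within distance $\delta$ of $C$, and let $J'$ be $\delta$-close to $J$ along $C$ at the points of $|T|$. Then $T=C$.
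\end{lemma}

\begin{proof}
Consider a sequence of counterexamples with $\delta\to0$. By the constancy theorem $\pi_*T=C$, and $r^2=\int_T|y|^2$ is positive. The form $\langle iy,\nabla y\rangle$ vanishes on $L$. By \eqref{e:close}, its differential on $v\wedge J'v$ is at least $|\nabla y(v)|^2-c|y|^2|v|^2$. Lemma \ref{l:basic}(a) gives
\begin{equation}\label{e:tilt}
\int_T|\nabla y|^2=O(r^2),
\end{equation}
with $\nabla y$ restricted to the tangent planes. The Jacobian of $\pi$ on those planes is $1+O(|\nabla y|^2)$. So, by the area formula, outside a subset of $C$ of measure $O(r^2)$ each fiber meets $T$ exactly once, positively. Over $C^+\setminus C$ the Jacobian vanishes, since $\pi$ is holomorphic of degree zero there.

Define a section and a function on $C$ by summing over fibers with signs:
\[
u=r^{-1}\pi_*(yT),\qquad g=r^{-2}\pi_*(|y|^2T).
\]
Since $T$ is closed, \eqref{e:tilt} bounds both in $BV$. Thus a subsequence of the $u$ converges in $L^1$ to some $u_\infty$, and the $g$ are bounded in $L^2$. Also $\int_Cg=1+O(\delta^2)$, and $g=|u|^2$ outside the exceptional set.

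Let $\psi$ be a smooth $N^*$-valued $(1,0)$-form satisfying the adjoint boundary condition, which says that $\re\psi(y)$ vanishes on $L$. Put $\Theta=\nabla y+(Ay)\circ d\pi$. With the usual normalization of the adjoint,
\begin{equation}\label{e:weak}
d\re\psi(y)=\langle y,D^*\psi\rangle\,\pi^*dA-\re(\psi\wedge\Theta).
\end{equation}
The forms $d\pi$ and $\Theta$ are complex linear for the linearization of $J$ along $C$, and $J'$ satisfies \eqref{e:close} with respect to this linearization with constant $O(\delta)$. Hence $\psi\wedge\Theta=O(\delta(|y|+|\nabla y|))$ on the tangent planes of $T$. Evaluate \eqref{e:weak} on $T$ and divide by $r$ to get $\int\langle u_\infty,D^*\psi\rangle=0$. Since $D^*$ is onto, $u_\infty=0$. Then $g\to0$ in measure, and the $L^2$ bound gives $\int_Cg\to0$, a contradiction.
\end{proof}

\subsection{Changing the germ}

\begin{proposition}\label{p:germ}
Let $J$ be smooth with curve list $\cS$, and let $C\in\cS$. Let $J'$ be a smooth tame structure near $C$ for which $C$ is holomorphic, and which agrees with $J$ near a closed collar $B$ of $\partial C$. Suppose both normal operators are invertible and have the same sign. Then $J$ can be changed smoothly, in an arbitrarily small neighborhood of $\overline{C\setminus B}$, so as to equal $J'$ near $C$ and still have curve list $\cS$.
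\end{proposition}

\begin{proof}
The segment from $J$ to $J'$ keeps $C$ holomorphic and gives a path of normal operators. By Lemma \ref{l:connected}, we can make all these operators invertible by reparametrizing and adding zeroth order terms that vanish over $B$. Such a term is realized by adding to the structure a horizontal-to-vertical term linear in $y$ and applying $\mathsf r$. We obtain a smooth path $J_s$ of tame structures near $C$ from $J$ to $J'$, constant over $B$ and $C^+\setminus C$, along which $C$ is holomorphic and transversely cut out.

Subdivide the path so that each piece $[s_k,s_{k+1}]$ lies in the range where Lemma \ref{l:rigid} applies for a single reference structure. Suppose $J^k$ has curve list $\cS$ and equals $J_{s_k}$ near $C$. Replace it near $C$ by $J_{s_k+\beta_i(s_{k+1}-s_k)}$, where $0\le\beta_i\le1$, $\beta_i=1$ near $C$, and the supports of the $\beta_i$ shrink to $C$. The resulting cone fields have $\limsup$ contained in the field obtained from $\cC(J^k)$ by adding all $J_s$-complex lines at points of $C$. This field has the same cycles as $J^k$, because the part of a rectifiable current that lies on $C$ is tangent to $C$. By Lemmas \ref{l:persist} and \ref{l:rigid}, the new structure has curve list $\cS$ for large $i$. Take it as $J^{k+1}$.
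\end{proof}

\section{Changing the structure near a three-manifold}\label{s:three}
In this section $C^*$ is a connected noncompact Riemann surface, and $W^*=C^*\times(0,1)$ is embedded in $X^\circ\setminus L$. We give $W^*$ the product real analytic structure. We fix a smooth submersion $\tau\colon W^*\to(0,1)$ whose level sets, the \emph{leaves}, are graphs over $C^*$ on which $\omega$ is positive. We assume that
\begin{equation}\label{e:wild}
\text{$\tau$ is not constant on any real analytic arc.}
\end{equation}
Lemma \ref{l:wild} provides such functions. Call $J$ \emph{analytic at} $x\in W^*$ if near $x$ there are $J$-holomorphic coordinates which identify $W^*$, real analytically, with an open subset of $\R^3\subset\C^3$.

\subsection{Cycles cannot leave a leaf}

\begin{lemma}\label{l:reflect}
Let $T$ be a cycle which, near $W^*$, is $J$-holomorphic off $W^*$. Suppose its restriction $T'$ to $W^*$ is tangent to the leaves. Suppose also that $J$ is analytic at all points of $W^*$ in the support of $T'$, except on a compact $1$-manifold $Z$ on which $\tau$ has isolated critical points. Then $T'$ is a locally finite sum of whole leaves.
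\end{lemma}

\begin{proof}
Work near a point where $J$ is analytic. Let $c$ be complex conjugation and put $T''=T-T'$. Since $c_*T'=T'$, the current $T''-c_*T''=T-c_*T$ is closed, and its tangent planes are positively oriented complex lines. By (HS), $T''$ is supported in an analytic curve $V$. Hence $\partial T'=-\partial T''$ is supported in $V\cap\R^3$, a locally finite union of points and real analytic arcs.

The current $\partial T'$ is locally flat and closed. On each arc it is therefore a constant multiple of the arc, and it has no part supported on points \cite[4.1.20, 4.1.31]{Fe}. For every test function $f$,
\[
\partial T'(f\,d\tau)=T'(df\wedge d\tau)=0.
\]
By \eqref{e:wild} all the multiples are zero. So $\partial T'$ is supported on $Z$, and there the same argument shows that it vanishes.

In coordinates $(x,\tau)$, $T'$ is a positive measure times $\partial_{x_1}\wedge\partial_{x_2}$. Since $T'$ is closed, this measure is the product of $dx$ with a measure in $\tau$. Since $T'$ is integer rectifiable, the latter is a sum of atoms of integer mass.
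\end{proof}

\subsection{Thin changes}
We use one fact of linear algebra. An element $\sum v_i\wedge Jv_i$ of $\cC(J)$ is nondegenerate on the complex span of the $v_i$. So it lies in $\Lambda^2TW^*$ only if all the lines $\C v_i$ are tangent to $W^*$.

\begin{lemma}\label{l:nested}
Let $W_1\subset W^*$ be compact and disjoint from the members of $\cS$. Let $J_s$, $0\le s\le1$, be a continuous path of tame structures on $TX|_{W^*}$, starting at $J$ and constant outside $W_1$. Let $\cK\subset\Lambda^2TW^*|_{W_1}$ be a closed field of $\omega$-positive convex cones containing every $J_s$-complex line tangent to $W^*$ over $W_1$. Suppose $\cC(J)+\cK$ has curve list $\cS$. Then $J$ can be changed in an arbitrarily small neighborhood of $W_1$ to a structure with curve list $\cS$ which equals $J_1$ on $W^*$.
\end{lemma}

\begin{proof}
Divide $[0,1]$ into $n$ equal intervals. Over $W_1$, let $\cC_k$ be the cone spanned by the $J_s$-complex lines for $s$ in the $k$th interval, and put
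\[
\cK_n=\sum_{k=1}^n\bigl(\cC_k\cap\Lambda^2TW^*\bigr).
\]
By Carath\'eodory's theorem, an element of $\cK_n$ is a sum of at most three elements of these summands, each of which is a sum of boundedly many complex lines. Positivity of $\omega$ bounds the terms. Passing to limits and using the fact above gives $\limsup\cK_n\subset\cK$. By Lemma \ref{l:persist} we may fix $n$ so that $\cC(J)+\cK_n$ has curve list $\cS$.

Suppose $J^k$ equals $J_{k/n}$ on $W^*$ and $\cC(J^k)+\cK_n$ has curve list $\cS$. The part of a cycle that lies on $W^*$ is tangent to $W^*$, and
\[
(\cC_{k+1}+\cK_n)\cap\Lambda^2TW^*=\cK_n .
\]
Therefore $\cC(J^k)+\cC_{k+1}+\cK_n$ has the same cycles as $\cC(J^k)+\cK_n$. Extend the next interval of the path to a neighborhood of $W_1$, starting at $J^k$. Cut off its parameter by functions equal to $1$ on $W_1$ whose supports shrink to $W_1$. By Lemma \ref{l:persist}, a sufficiently thin cutoff gives $J^{k+1}$ such that $\cC(J^{k+1})+\cK_n$ has curve list $\cS$. The required structure is $J^n$.
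\end{proof}

\begin{proposition}\label{p:three}
Let $J$ be smooth with curve list $\cS$, whose members miss $W^*$. Let $J'$ be a smooth tame structure near $W^*$ for which $W^*$ is totally real. Suppose $J=J'$ near the complement in $W^*$ of a compact set. Then $J$ can be changed, in a small neighborhood of a compact subset of $W^*$, to a structure with curve list $\cS$ which equals $J'$ near $W^*$.
\end{proposition}

\begin{proof}
The set $Z$ where $W^*$ is not totally real for $J$ is the zero set of a section of a complex line bundle. After a small compactly supported perturbation of $J$, it is a compact $1$-manifold on which $\tau$ has isolated critical points. Choose a compact $W_1\subset W^*$ whose interior contains the closure of $\{x\in W^*:J_x\ne J'_x\}$.

Near the totally real manifold $W^*\setminus Z$ there is an analytic structure $J^{\rm an}$ that agrees with $J$ along it. To construct one, embed a complexification of $W^*\setminus Z$ by a smooth map that is the identity on the real locus and has complex linear derivative there. Move from $J$ to $J^{\rm an}$ along segments, using a cutoff which equals $1$ near $W_1\setminus Z$ and is supported near $W_1$ in the set where $|J^{\rm an}-J|\le\eta\operatorname{dist}(\cdot,Z)$. The result is continuous, is unchanged on $W^*$, and has curve list $\cS$ for small $\eta$. So we may assume that $J$ is analytic along $W_1\setminus Z$.

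Next we construct a path from $J$ to $J'$ on $TX|_{W^*}$. Let $P$ be the tangent plane to the leaf, with the complex structure $j$ lifted from $C^*$, and set
\[
Q=\{u:\ \omega(v,Ju)+\omega(u,jv)=0\text{ for all }v\in P\}.
\]
Replacing $v$ by $jv$ shows that $Q$ is $J$-invariant. Taking $u=v$ shows that $Q$ is a complement of $P$. By the definition of $Q$, the structure $\hat J=j\oplus J|_Q$ is tame. Define $\hat J'$ from $J'$ in the same way, and follow the segments
\[
J\longrightarrow\hat J\longrightarrow\hat J'\longrightarrow J'.
\]
Where $J=J'$ this path goes out and returns along one segment, so we can shorten it to be constant outside $W_1$.

We claim that off $Z$ the only possible complex line in $TW^*$ along this path is $P$. On the middle segment $P$ is complex, and a $3$-space contains at most one complex line. On the first segment the space $U=P+JP=P\oplus(U\cap Q)$ is invariant. Since $W^*$ is totally real for $J$, we have $U\cap TW^*=P$. A complex line in $TW^*$ maps to a complex subspace of $TX/U$ of real dimension at most one, so it lies in $U$ and equals $P$. The third segment is like the first.

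Let $\cK$ be the cone field over $W_1$ spanned by $P$ and by all complex lines in $TW^*$ that occur along the path. Lemma \ref{l:reflect} applies to any $(\cC(J)+\cK)$-cycle. The part $T'$ of the cycle is supported in the compact set $W_1$, which contains no whole leaf, so $T'=0$. Thus $\cC(J)+\cK$ has the same cycles as $J$. By Lemma \ref{l:nested} we can make $J=J'$ on $W^*$. A last change, which is arbitrarily $C^0$-small if made in a thin enough neighborhood, gives $J=J'$ near $W^*$.
\end{proof}

\section{A local model for cancellation}\label{s:model}
Let $C$ be a compact connected bordered Riemann surface with a coordinate $\zeta\in\C/\Z$, $\im\zeta\ge0$, near each boundary component. Let $C^+$ be a slight enlargement. Let $\pi\colon Y\to C^+$ be the sum of the trivial and the canonical line bundle, with fiber coordinate $y=(w,\phi)$. Put $t=\re w$ and
\[
L_Y=\{x\in\partial C,\ w\in\R,\ \phi\in\R\,d\zeta\},\qquad W=\{x\in C,\ w\in[0,1],\ \phi=0\}.
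\]
We identify $W$ with $C\times[0,1]$. Given a continuous right hand side $F=(F_1,F_2)$, let $J_F$ be the almost complex structure on $Y$ which is standard on the fibers, makes $\pi$ holomorphic, and whose holomorphic sections are the solutions of
\begin{equation}\label{e:model}
\dbar w=F_1(x,y),\qquad\dbar\phi=F_2(x,y).
\end{equation}
Solutions over $C$ are always required to have boundary on $L_Y$. By Stokes' theorem they satisfy
\begin{equation}\label{e:stokes}
\im\int_CF_2(x,y(x))=0.
\end{equation}

\begin{lemma}\label{l:section}
A compactly supported $J_F$-cycle $T$ in $(Y,L_Y)$ with $\pi_*T=C$ contains the graph of a solution of \eqref{e:model} of class $W^{1,4}$.
\end{lemma}

\begin{proof}
The Jacobian of $\pi$ on $T$ is nonnegative, so almost every fiber over $C$ meets $T$ in one point $y(x)$. The identity \eqref{e:weak}, with $\Theta=\nabla y-F\circ d\pi$, now has no error term. It shows that the bounded section $y$ is a weak solution of \eqref{e:model} and the boundary condition. Apply elliptic regularity \cite[Appendix C]{MS1}.
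\end{proof}

\subsection{Three right hand sides}
Fix a closed collar $B=\{\im\zeta\le b\}$, and put $C^*=C\setminus B$ and $W^*=C^*\times(0,1)$. Choose a real analytic area form $dA$. Choose a smooth function $0\le\kappa\le1$ which is positive and real analytic on $C^*$ and zero elsewhere. Put $\Omega=i\kappa\,dA$ and
\[
D(w,\phi)=(\dbar w-\kappa\bar\phi,\ \dbar\phi).
\]

\begin{lemma}\label{l:linear}
The operator $D$ has index zero, and its kernel consists of the real constants $(c,0)$. For small real $\mu\ne0$, the operators $D\pm(0,\mu w\Omega)$ are invertible and have opposite signs.
\end{lemma}

\begin{proof}
The two $\dbar$-operators have indices $\chi(C)$ and $-\chi(C)$. If $D(w,\phi)=0$, then $\int_C\kappa\,\bar\phi\wedge\phi=\int_{\partial C}w\phi$. The left side is imaginary and the right side is real. So $\phi$ vanishes on $C^*$, hence everywhere, and $w$ is a real constant. The cokernel is detected by $(f_1,f_2)\mapsto\im\int f_2$, which is nonzero on $(0,\Omega)$. So the family has a simple crossing at $\mu=0$.
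\end{proof}

In particular there is a constant $M$ such that
\begin{equation}\label{e:est}
\|y-(c,0)\|_\infty\le M\|Dy\|_\infty,\qquad c=\text{the mean of $t$ over $C$}.
\end{equation}

Let $\delta>0$. By Lemma \ref{l:wild} there is a smooth function $\tau(x,t)$, arbitrarily $C^\infty$-close to $t$ and equal to $t$ outside $W^*$, which satisfies \eqref{e:wild}. Its level sets in $W$, which we again call leaves, include $C\times\{0\}$ and $C\times\{1\}$. They are graphs of real solutions of $\dbar t=\alpha(x,t)$, where $\alpha=-\dbar_x\tau/\partial_t\tau$. We take $\tau$ so close to $t$ that $|\partial_t\alpha|\le\delta$.

Finally let $0<\delta'\le\delta$. Let $\rho_0$ be a cutoff which is $0$ on $[0,\frac12]$ and $1$ on $[1,\infty)$. Put $\rho=\rho_0\bigl(|\phi|/(\delta't(1-t))\bigr)$ if $0<t<1$, and $\rho=1$ otherwise. Then $|(1-\rho)\phi|\le\delta'|t(1-t)|$. Define the continuous right hand sides
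\begin{align*}
F^a&=\bigl(\kappa\bar\phi,\ \ \mu\,w(1-w)\,\Omega\bigr),\\
F^b&=\bigl(\rho\kappa\bar\phi,\ \ \mu\,w(1-w)\,\Omega\bigr),\\
F^c&=\bigl(\kappa\bar\phi+\alpha,\ \ \mu\min\{t(1-t),0\}\,\Omega\bigr),
\end{align*}
and let $J^a,J^b,J^c$ be the corresponding structures. All three right hand sides vanish over $C^+\setminus C^*$. The structure $J^a$ is smooth, and the two end leaves are $J^a$-holomorphic, with the normal operators of Lemma \ref{l:linear}. Every leaf is $J^c$-holomorphic.

\begin{lemma}\label{l:integrable}
The structure $J^b$ is integrable near $C\times(0,1)$ and analytic along $W^*$. The manifold $W^*$ is totally real for $J^a$ and $J^b$.
\end{lemma}

\begin{proof}
Near $C\times(0,1)$ we have $\rho=0$. In a local holomorphic coordinate $x$, write $\phi=\varphi\,dx$ and solve $\dbar G\wedge dx=\mu\Omega$. Then $x$, $w$ and $\varphi-w(1-w)G(x)$ are holomorphic coordinates. Over $C^*$ the function $G$ is real analytic with $\dbar G\ne0$. So $W^*$ is a real analytic totally real submanifold in these coordinates, and is locally equivalent to $\R^3$. Along $W$ we have $J^a=J^b$.
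\end{proof}

\subsection{Interpolating from $F^b$ to $F^c$}
For $0\le\beta\le1$, put $F^\beta=(1-\beta)F^b+\beta F^c$.

\begin{lemma}\label{l:cone}
At a point of $W^*$, consider the cone spanned by the $J_{F^\beta}$-complex lines for all $\beta\in[0,1]$. Its intersection with $\Lambda^2TW$ is the ray of the tangent plane to the leaf.
\end{lemma}

\begin{proof}
Write $F^\beta$ at the point as $(\beta\alpha_0\,d\bar x,\ (1-\beta)v_0\,d\bar x\wedge dx)$, where $v_0\neq0$. On a $J_{F^\beta}$-complex line, $i\,dx\wedge d\bar x\ge0$ and
\[
dx\wedge dw=\beta\alpha_0\,dx\wedge d\bar x,\qquad dx\wedge d\varphi=(1-\beta)v_0\,dx\wedge d\bar x .
\]
Any element of the cone satisfies the same relations for an averaged value of $\beta$. Suppose it is nonzero and lies in $\Lambda^2TW$, so that $dw=dt$ and $d\varphi=0$ on it. If $dx\wedge d\bar x$ vanished on it, so would $dx\wedge dt$, and it would be zero. Hence $\beta=1$, and the first relation is the equation of the leaf.
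\end{proof}

\begin{lemma}\label{l:leaves}
Suppose $\delta$ and $|\mu|>0$ are small in terms of $M$. Then for every continuous function $\beta\colon Y\to[0,1]$, each solution of $\dbar y=F^\beta$ with $|w|\le2$ is a leaf.
\end{lemma}

\begin{proof}
A solution satisfies $|Dy|\le c_0(\delta+|\mu|)\min\{|w|,|1-w|\}$ for an absolute constant $c_0\ge1$. If $Mc_0(\delta+|\mu|)\le\frac13$, then \eqref{e:est} gives
\[
\|y-(c,0)\|_\infty\le\tfrac12\min\{|c|,|1-c|\}.
\]
If $c$ is $0$ or $1$, the solution is an end leaf. Note that $\re w(1-w)=t(1-t)+(\im w)^2$. If $c<0$ or $c>1$, the estimate shows that both this and $t(1-t)$ are everywhere negative, contradicting \eqref{e:stokes}.

If $0<c<1$, then $0<t<1$ everywhere, and \eqref{e:stokes} reads
\[
\int_C(1-\beta)\,\kappa\,\bigl(t(1-t)+(\im w)^2\bigr)\,dA=0 .
\]
So $\beta=1$ along the solution over $C^*$, and $Dy=(\alpha(x,t),0)$ on $C$. The leaves satisfy the same equation. If $y'$ is the leaf with the same mean $c$, then \eqref{e:est} gives $\|y-y'\|_\infty\le M\delta\|y-y'\|_\infty$. Hence $y=y'$.
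\end{proof}

\section{Cancelling a pair of curves}\label{s:cancel}

\begin{definition}\label{d:prepared}
An admissible $J$ is \emph{prepared} if it has a curve list $\cS$ and the following hold.
\begin{enumerate}
\item The members of $\cS$ are transversely cut out.
\item For some $r$, they lie in $\{|p|<r\}$, and $J=\Jst$ near $L\cap\{|p|\le r\}$.
\item If three distinct members are graphs of $f,f',f''$ near $L_k$, then $f(0),f'(0),f''(0)$ are not collinear in $\R^2$.
\end{enumerate}
\end{definition}

A holomorphic curve of area at most $E$ defines a cycle. So a prepared structure is regular, and its curves of the various classes $I$ are exactly the members of $\cS$. The boundary of a standard curve of class $I$ is isotopic to the union of central circles. Hence
\[
\wt(C)=\prod_ka_k^{\ell_k(C)}\,\Gamma_I
\]
for some $\ell(C)\in\Z^m$, which is well defined because $\Gamma_I$ belongs to a basis of the skein module \cite{Tu}. We call $(I,d,\chi,\ell)$ the \emph{type} of $C$.

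\begin{theorem}\label{t:cancel}
Let $J$ be prepared with curve list $\cS$, and let $C_0,C_1\in\cS$ have the same type and opposite signs. Then there is a prepared structure with curve list $\cS'=\cS\setminus\{C_0,C_1\}$. It agrees with $J$ near $L$, near the members of $\cS'$, and outside a compact subset of $X^\circ$.
\end{theorem}

\subsection{Embedding the model}
In Section \ref{s:model} take $C=C_0$, with $\zeta=\zeta_0$ near the boundary.

\begin{lemma}\label{l:embed}
There is an embedding $\Phi$ of a neighborhood of $W\subset Y$ into $X^\circ$ such that:
\begin{enumerate}
\item $\Phi(C\times\{i\})=C_i$ for $i=0,1$, and $\Phi^{-1}(L)=L_Y$;
\item $\Phi(W)$ meets the members of $\cS'$ only in $L$;
\item $\Phi^*\omega$ tames the complex structure of $Y$, and $\Phi$ is holomorphic for $J=\Jst$ near $\partial C\times[0,1]$.
\end{enumerate}
\end{lemma}

\begin{proof}
Near $L_k$, $k\in I$, let $C_i$ be the graph of $f_i$. Write $f_1-f_0=(e_1,e_2)$, which is real and nonzero on the boundary. Over a narrow collar define
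\begin{equation}\label{e:collar}
\Phi(\zeta,w,\varphi\,d\zeta)=\bigl(\zeta,\ f_0+w(e_1,e_2)+\varphi(-e_2,e_1)\bigr).
\end{equation}
This is a holomorphic chart taking $L_Y$ to $L$. On any other member of $\cS$, the coordinate $\varphi$ is a holomorphic function of $\zeta$, not identically zero by Definition \ref{d:prepared}(3). Its zeros are isolated, so (2) holds over a sufficiently narrow collar.

\emph{A homotopy.} The curves $C_0$ and $C_1$ are diffeomorphic. We extend \eqref{e:collar} to a homotopy $u\colon C\times[0,1]\to X^\circ$ between them which meets $L$ only over $\partial C$. The space $X^\circ\setminus L$ is simply connected, so the only obstruction is a class in $H_2(X^\circ\setminus L)$. Its image in $H_2(X^\circ)=\Z$ is the difference of the degrees, which is zero. So the class is a sum $\sum m_k\sigma_k$ of meridian spheres $\sigma_k$ of the $L_k$. There is thus a homotopy in $X^\circ$ whose interior crosses $L_k$ algebraically $\pm m_k$ times. By \cite[Section 2]{ES}, the skein weight is constant under homotopies that are holomorphic along the embedded boundary, except that each interior crossing with $L_k$ multiplies it by $a_k^{\pm2}$ according to the sign of the crossing. Since $\ell(C_0)=\ell(C_1)$, all $m_k$ vanish.

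\emph{Symplectic slices.} We use Gromov's parametric and relative $h$-principle for isosymplectic immersions \cite[3.4.2]{Gr}, \cite{EM}. It applies to a family of maps $u_t$ of a surface into a symplectic $6$-manifold, covered by symplectic bundle monomorphisms for area forms $\sigma'_t$, with $u_t^*\omega-\sigma'_t$ exact relative to a region where the family is already a solution. The conclusion is that the family is homotopic, relative to that region, to immersions inducing $\sigma'_t$. Our target is $X^\circ\setminus L$. The surfaces $u_t$ all have the same positive area, so there are area forms $\sigma'_t$ with this integral that agree with $u_t^*\omega$ on a narrow collar and near $t=0,1$. The space of symplectic monomorphisms $\R^2\to\R^6$ is homotopy equivalent to $S^5$, so the bundle maps extend over $C\times[0,1]$. We may therefore assume that all $u_t$ are symplectic immersions. By general position, $u$ is an immersion with finitely many transverse interior double points, and it satisfies (2).

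\emph{Double points.} Extend $u$ slightly to $t<0$. The line field $\ker u^*\omega$ is transverse to the slices. It is tangent to $\partial C\times[0,1]$, since that surface is isotropic. From one preimage of a double point, follow this field to a point with $t<0$. In general position the resulting arc contains no other preimage of a double point. On the sheet containing the arc, choose a vector field $v$ in $\ker u^*\omega$, supported near the arc, whose flow carries the double point to $t<0$. The form $\iota_v\omega$ is conormal to the sheet, so $v$ extends to a Hamiltonian vector field supported near the arc. Apply its flow to the other sheet only. The slices remain symplectic, the double point moves out of $C\times[0,1]$, and no new one appears. Repeating this and narrowing the collar, we make $u$ an embedding.

\emph{Normal directions.} Using $\mathsf r$ and a partition of unity, choose a tame complex structure on $u^*TX$ which restricts to that of $C$ on each slice and equals $\Jst$ over the collar. Split $u^*TX=TC\oplus\C\,\partial_tu\oplus Q$, extending the splitting given by \eqref{e:collar}. The Maslov class of $L$ vanishes, so $Q$ with its real boundary condition has Maslov index $-2\chi(C)$. The canonical bundle has the same index. Hence their identification over the collar extends over $W$, and the tubular neighborhood theorem gives $\Phi$.
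\end{proof}

\subsection{Proof of Theorem \ref{t:cancel}}
Identify a neighborhood of $W$ with its image under $\Phi$. Choose the collar $B$ inside the open collar where $\Phi$ is holomorphic. Then choose $\kappa$, and after that $\mu$, $\delta$ and $\tau$. We take $\mu$ and $\delta$ small enough for Lemmas \ref{l:linear} and \ref{l:leaves}, and so that all the structures of Section \ref{s:model} are tame near $W$. By Lemma \ref{l:linear}, we can choose the sign of $\mu$ so that $C_0$ has the same sign for $J^a$ as for $J$. The same then holds for $C_1$, because in both structures the two signs are opposite.

Every change below is supported in a small neighborhood of $\overline{C^*}\times[0,1]$. This compact set misses $L$ and the members of $\cS'$.

\emph{Step 1: inserting $J^a$.} Near $B\times[0,1]$ the structure $J$ is $J_F$ with $F=0$. Replace $F$ there by $\beta_1(x)\beta_2(y)F^a$. Here $\beta_2$ is a fixed cutoff equal to $1$ near $W$, and $\beta_1$ equals $1$ near $B$ and has support shrinking to $B$. Since $\kappa$ vanishes on $B$ and $F^a$ vanishes on $C_0\cup C_1$, the change is arbitrarily small in the sense of \eqref{e:close} along both curves, and in $C^0$. The normal operators change arbitrarily little in norm. By Lemmas \ref{l:persist} and \ref{l:rigid}, the curve list and the signs are preserved. Now $J=J^a$ near $B'\times[0,1]$, for a slightly larger collar $B'$.

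Apply Proposition \ref{p:germ} to $C_0$ and $C_1$, with the collar $B'$. Then $J=J^a$ near $W\setminus W^*$. By Lemma \ref{l:integrable} and Proposition \ref{p:three}, we can make $J=J^a$ near all of $W$, still with curve list $\cS$.

\emph{Step 2: inserting $J^b$.} We have $|F^b-F^a|\le\delta'|t(1-t)|$. Interpolate with a fixed cutoff and take $\delta'$ small. By Lemmas \ref{l:persist} and \ref{l:rigid}, we may assume that $J=J^b$ on a neighborhood $U\subset\{|w|<2\}$ of $W$, with the same curve list.

\emph{Step 3: making the leaves holomorphic.} Choose cutoffs $\beta_i$ equal to $1$ near $W$, with supports in $U$ shrinking to $W$. Let $J_i$ equal $J_{F^{\beta_i}}$ on $U$ and $J$ elsewhere. Let $\cC$ be obtained from $\cC(J)$ by adding along $W$ all $J_{F^\beta}$-complex lines, $0\le\beta\le1$. Then $\limsup\cC(J_i)\subset\cC$. Since $F^b=F^c$ on $W\setminus W^*$, we have $\cC=\cC(J)$ off $W^*$.

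We claim that every $\cC$-cycle $T$ is a sum of leaves of $W$ and a $J$-cycle. By Lemmas \ref{l:cone}, \ref{l:integrable} and \ref{l:reflect}, the restriction $T'$ of $T$ to $W^*$ is a sum of leaves over $C^*$. The sum is finite by the area bound. Suppose the leaf $\{\tau=c\}$ occurs in it with multiplicity $k$. Near a circle where this leaf meets $B\times\{c\}$, consider
\[
T-T'-k\,(B\times\{c\}).
\]
This current is closed and has complex tangent planes, and $J$ is integrable there. By (HS) it is an integer combination of analytic curves. A curve with negative coefficient would be contained in $B\times\{c\}$. No such curve passes through a point of the circle, because $\pi$ would be an open map on it. So $T-T'$ contains $B\times\{c\}$ with multiplicity at least $k$ near the circle. By (HS) again, it does so along the whole collar. Subtracting the whole leaves from $T$ proves the claim.

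It follows from Lemma \ref{l:compact} that all $J_i$-cycles have $n\ge0$ for large $i$. Consider a convergent sequence of $J_i$-cycles with $n\le1$. Its limit consists of members of $\cS'$ and at most one leaf, possibly $C_0$ or $C_1$. These have boundary on different components of $L$, so they are disjoint by Lemma \ref{l:embed}(2). For large $i$ the cycles split accordingly. A piece near a member of $\cS'$ is a $J$-cycle and equals that member. A piece near the leaf lies in $U$. By Lemmas \ref{l:section} and \ref{l:leaves} it contains a leaf, and it equals that leaf because their areas agree. So we may fix $i$ such that every $J_i$-cycle with $n\le1$ consists of members of $\cS'$ and at most one leaf.

\emph{Step 4: removing the leaves.} Let $\beta'$ be a cutoff equal to $1$ near $W$ and supported where $\beta_i=1$. For $\eta>0$, subtract $(0,\eta\mu\beta'\Omega)$ from the right hand side. Where $\beta'=1$ the second component becomes
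\[
\mu\bigl(\min\{t(1-t),0\}-\eta\bigr)\Omega .
\]
By \eqref{e:stokes} and Lemma \ref{l:section}, this region contains no cycle with winding numbers $n(C_0)$. Let $\eta\to0$ and apply Lemma \ref{l:compact}, splitting the cycles as in Step 3. No leaf can occur in a limit of cycles with $n\le 1$. So for small $\eta$ the new structure has curve list $\cS'$.

This structure is continuous, and is smooth outside a compact set that misses $L$ and the members of $\cS'$. By Lemma \ref{l:persist}, a sufficiently close smooth approximation has the same curve list. It is prepared. \qed

\section{Enumerative meaning of the coefficients}\label{s:proof}
It remains to find one prepared structure to which Theorem \ref{t:ES} applies. The idea of straightening the boundaries by stretching around $L$ is from \cite{ES}. We need a version that is uniform in the genus and the degree.

\subsection{Straightening the boundary}
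Let $N_k(\Lambda)\subset N_k$ be the set where $|\im\zeta_i|\le\Lambda$ for $i=0,1,2$.

\begin{lemma}\label{l:straight}
There is $\Lambda$ with the following property. Let $T$ be a cycle, for any structure, which is $\Jst$-holomorphic in $N_k(\Lambda)$. Then $n_k(T)\ge0$. Near $L_k$ it is empty if $n_k(T)=0$, and is a standard graph if $n_k(T)=1$.
\end{lemma}

\begin{proof}
Take counterexamples $T_i$ with $\Lambda_i\to\infty$. Push their parts in $N_k(\Lambda_i)$ forward to the product of three spheres from Section \ref{ss:acs}, where $L_k$ becomes a product of three circles. A subsequence converges, away from this torus and the polar divisors, to a positive holomorphic chain $T$ of area at most $E$. By Bishop's theorem $T$ extends across the divisors.

The circles cut the spheres into six disks, and the projection of $T$ has constant multiplicity over each. All the disks except $\{\im\zeta_0>0\}$ have area $2E$, so they have multiplicity zero. Thus $\zeta_1$ and $\zeta_2$ are constant on each component of $T$, and $T$ is a sum of $n\ge0$ disks $\{\im\zeta_0>0\}\times\{\text{real point}\}$. For large $i$ we have $n_k(T_i)=n$.

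Let $c$ be complex conjugation. By Lemma \ref{l:basic}(a), the doubles $T_i-c_*T_i$ are closed across the torus. By (HS) they are positive holomorphic chains, and they converge to the double of $T$. If $n=0$ they eventually miss a neighborhood of the torus. If $n=1$ they eventually have degree one over an annulus about the real $\zeta_0$-circle. They are then graphs of holomorphic maps invariant under $c$, and $T_i$ is the upper half. In each case $T_i$ was not a counterexample.
\end{proof}

\subsection{A prepared structure}

\begin{proposition}\label{p:prepared}
There is a prepared structure compatible with $\omega$.
\end{proposition}

\begin{proof}
Fix $\Lambda$ as in Lemma \ref{l:straight}. We first make $J$ equal to $\Jst$ on the part of $N_k(\Lambda)$ that cycles can reach, while keeping it cylindrical at infinity.

Take a metric on $S^3$ which is the flat product on the tubes $|q|\le3$. For large $R$, define on $\{|p|\ge1\}$
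\[
g_R=h\,|dq|^2+h^{-1}|\nabla p|^2,\qquad h=\min\bigl\{|p|,\ \max\{(3-|q|)^{-2},\,|p|^2/R^2\}\bigr\},
\]
with $h=|p|$ outside these tubes. Here $|dq|^2$ denotes the whole metric of the base. The function $\log h$ is Lipschitz for $g_R$, uniformly in $R$. Rescaling canonical coordinates by $h^{\pm1/2}$ therefore gives Darboux charts of uniform size, in which $g_R$ is uniformly Euclidean and $L$ is affine. On $N_k(\Lambda)\cap\{|p|\le2R\}$ the metric $g_R$ is uniformly equivalent to that of $\Jst$. For $|p|\ge R^2$ it is the conical metric of a cylindrical structure. By patching metrics, choose an admissible compatible $J$ which equals $\Jst$ on $N_k(\Lambda)\cap\{|p|\le R\}$, is independent of $R$ on $\{|p|\le2\}$, and has metric uniformly equivalent to $g_R$.

By Lemma \ref{l:basic}(c), the components of $J$-cycles have diameter bounded independently of $R$. Since $h\le|p|$, the function $|p|^{1/2}$ varies by a bounded amount on each of them. Within $\{|p|\ge r\}$, the $g_R$-distance from $q=0$ to $|q|=3$ is at least $\frac12\log r$. So a component that reaches far out stays over one tube and has $n=0$, which is impossible. Hence all cycles lie in $\{|p|<r\}$ for some $r$ independent of $R$. Fix $R>r$. Lemma \ref{l:straight} then applies to every $J$-cycle.

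Now perturb $J$ slightly among compatible structures, within $\{|p|\le R\}$ and outside the $N_k(\Lambda)$ and a small neighborhood of $\CP$. The preceding conclusions persist. Let $T$ be a $J$-cycle with $n(T)\le1$. By the theorem of Rivi\`ere and Tian \cite{RT}, a closed $J$-holomorphic integer rectifiable current for a smooth compatible $J$ is a holomorphic curve with isolated singularities and integer multiplicities. Near $L$ the cycle is described by Lemma \ref{l:straight}, and near $o$ it is an analytic curve, which lifts to $X$. So $T$ is a finite sum of simple compact curves in $(X,L)$. Each has $n\ge0$ and $n\ne0$. Each is therefore a standard curve of some class $I$, and occurs once.

These curves are simple and enter the region where $J$ may vary. The usual transversality arguments for moduli spaces and their evaluation maps apply; see \cite[Chapter 3]{MS1}, \cite{OZ} and \cite[Appendix A]{ES}. For a generic perturbation the curves are transversely cut out, embedded, disjoint from each other and from $\CP$, and satisfy Definition \ref{d:prepared}(3).

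If there were infinitely many, Lemma \ref{l:compact} would give a convergent sequence of distinct ones. The limit has connected support, so it is a single such curve. This contradicts Lemma \ref{l:rigid}. Hence $J$ is prepared.
\end{proof}

\subsection{Proof of Theorem \ref{t:main}}
Start with the structure of Proposition \ref{p:prepared}. Compare coefficients in \eqref{e:ES}. The signed number of curves of type $(I,d,\chi,\ell)$ is $c_{I,d,\chi}$ if $\ell=0$, and is zero otherwise.

As long as two curves have the same type and opposite signs, remove them by Theorem \ref{t:cancel}. The structure is unchanged near the remaining curves, so these keep their types and signs. The curve list is finite, so the process stops. At that point all curves of a given type have the same sign. There are then no curves with $\ell\ne0$, and exactly $|c_{I,d,\chi}|$ curves of type $(I,d,\chi,0)$. They are standard, so they have $|I|$ boundary components. \qed

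\appendix

\section{Two general position lemmas}

\subsection{Invertible operators of a given sign}

\begin{lemma}\label{l:connected}
Let $D_s$, $0\le s\le1$, be a smooth path of real linear Cauchy--Riemann operators of index zero, on a bundle of complex rank two with totally real boundary condition over a connected surface $C$. The complex structures on $C$ and the bundle may depend on $s$, but suppose all data are constant over a closed collar $B$. Suppose $D_0$ and $D_1$ are invertible with the same sign. Then they are joined by a path of invertible operators of the form $D_s+A$, with $A$ of order zero and vanishing over $B$.
\end{lemma}

\begin{proof}
All operators below have this form. Let $Dv=0$ with $v\ne0$. The map
\[
(\dot v,\dot A)\longmapsto D\dot v+\dot Av
\]
is onto: an element $\psi$ of its cokernel satisfies $D^*\psi=0$ and vanishes on an open set, so it is zero by unique continuation. On the kernel of this map, $\dot v(x)$ takes every value, for any interior point $x$. Otherwise there would be a nonzero $\psi$ that vanishes on an open set and satisfies $D^*\psi=0$ away from $x$, which is again impossible.

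By the Sard--Smale theorem, a generic path from $D_0$ to $D_1$ fails to be invertible only at finitely many transverse crossings of corank one. Since the fiber has real dimension four, we may also assume that the kernels there vanish nowhere on $\overline{C\setminus B}$. The sign changes at each crossing, so their number is even. We show how to remove two consecutive crossings $D',D''$, with kernel elements $v',v''$.

Join $v'$ to $v''$ by sections $v_u$ that satisfy the boundary condition and solve the equation over $B$. By the statement about evaluation, a generic such path has no zeros on $\overline{C\setminus B}$. Also join the parameters $s$ of $D'$ and $D''$ by a path $s(u)$. The terms $A$ with $(D_{s(u)}+A)v_u=0$ form a nonempty affine space. So $D'$ and $D''$ are joined by operators annihilating the $v_u$.

Within these affine spaces, corank at least two has codimension at least two. Indeed, suppose a second kernel element $\tilde v$ equals $fv_u$ on an open set, with $f$ real. Then $\dbar f=0$, so $f$ is locally constant and $\tilde v$ is a multiple of $v_u$. So if $\tilde v$ is independent of $v_u$, we can prescribe $\dot A\tilde v$ freely on an open set while keeping $\dot Av_u=0$. These variations span the cokernel. We may therefore take the path from $D'$ to $D''$ to have corank one throughout.

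The operators of corank one form a hypersurface, whose two sides are distinguished by the sign. Push this path off to the side on which the original path lies before $D'$ and after $D''$. This removes both crossings.
\end{proof}

\subsection{Level sets without analytic arcs}

\begin{lemma}\label{l:wild}
In the notation of Section \ref{s:model}, consider the Fr\'echet space of smooth functions $f$ on $C\times\R$ that vanish outside $W^*$. For a residual set of $f$, the function $\tau=t+f$ is not constant on any real analytic arc in $W^*$.
\end{lemma}

\begin{proof}
Fix a closed box $Q\subset W^*$ in analytic coordinates $(x_1,x_2,x_3)$, and an integer $n$. Consider the arcs $\gamma\colon[-1/n,1/n]\to Q$ with first coordinate $s+\text{const}$ that extend holomorphically to $|s|<2/n$ with modulus at most $n$. They form a compact family. Countably many such families contain a piece of every analytic arc. The set of $f$ for which $\tau$ is constant on some arc of a given family is closed. By Baire's theorem it suffices to show that this set has empty interior.

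After a small change of $f$, the function $\tau$ equals a polynomial $P$ on $Q$. Add $e^{-\sqrt k}\sin(kx_1)$, multiplied by a fixed cutoff equal to $1$ on $Q$. This term tends to zero in $C^\infty$ as $k\to\infty$. If the sum were constant on $\gamma$, then $e^{-\sqrt k}\sin(k\gamma_1(s))=\text{const}-P(\gamma(s))$ on the whole disk $|s|<2/n$. The right side is bounded independently of $k$ and $\gamma$. At $s=i/n$ the left side has modulus at least $e^{-\sqrt k}\sinh(k/n)$. This is impossible for large $k$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Al1} H.~Alexander, \emph{Continuing 1-dimensional subvarieties}, Math. Ann. 191 (1971).

\bibitem{Al2} H.~Alexander, \emph{Holomorphic chains and the support hypothesis conjecture}, J. Amer. Math. Soc. 10 (1997).

\bibitem{BS} S.~Bai and M.~Swaminathan, \emph{Bifurcations of embedded curves and toward an extension of Taubes's Gromov invariant to Calabi--Yau 3-folds}, Duke Math. J. 173 (2024).

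\bibitem{CKN} S.~Chauhan, P.~Kucharski, L.~Nakamura, D.~Noshchenko, R.~Pichai, V.~K.~Singh and M.~Sto\v{s}i\'c, \emph{Worldsheet skeins and block decomposition of quivers}, arXiv:2611.07455.

\bibitem{Ch} E.~M.~Chirka, \emph{Complex analytic sets}, Kluwer, 1989.

\bibitem{DIW} A.~Doan, E.-N.~Ionel and T.~Walpuski, \emph{The Gopakumar--Vafa finiteness conjecture}, arXiv:2103.08221.

\bibitem{DW} A.~Doan and T.~Walpuski, \emph{Castelnuovo's bound and rigidity in almost complex geometry}, Adv. Math. 379 (2021).

\bibitem{ES} T.~Ekholm and V.~Shende, \emph{Skeins on branes}, arXiv:1901.08027.

\bibitem{ES2} T.~Ekholm and V.~Shende, \emph{Colored HOMFLYPT counts holomorphic curves}, arXiv:2101.00619.

\bibitem{ES3} T.~Ekholm and V.~Shende, \emph{Counting bare curves}, arXiv:2406.00890.

\bibitem{EM} Y.~Eliashberg and N.~Mishachev, \emph{Introduction to the $h$-principle}, Amer. Math. Soc., 2002.

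\bibitem{Fe} H.~Federer, \emph{Geometric measure theory}, Springer, 1969.

\bibitem{Gr} M.~Gromov, \emph{Partial differential relations}, Springer, 1986.

\bibitem{HS} R.~Harvey and B.~Shiffman, \emph{A characterization of holomorphic chains}, Ann. of Math. 99 (1974).

\bibitem{IP} E.-N.~Ionel and T.~Parker, \emph{The Gopakumar--Vafa formula for symplectic manifolds}, Ann. of Math. 187 (2018).

\bibitem{LP} J.~Lee and T.~Parker, \emph{A structure theorem for the Gromov--Witten invariants of K\"ahler surfaces}, J. Differential Geom. 77 (2007).

\bibitem{MS1} D.~McDuff and D.~Salamon, \emph{$J$-holomorphic curves and symplectic topology}, 2nd ed., Amer. Math. Soc., 2012.

\bibitem{MS2} D.~McDuff and D.~Salamon, \emph{Introduction to symplectic topology}, 3rd ed., Oxford Univ. Press, 2017.

\bibitem{OZ} Y.-G.~Oh and K.~Zhu, \emph{Embedding property of $J$-holomorphic curves in Calabi--Yau manifolds for generic $J$}, Asian J. Math. 13 (2009).

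\bibitem{OV} H.~Ooguri and C.~Vafa, \emph{Knot invariants and topological strings}, Nuclear Phys. B 577 (2000).

\bibitem{Pa} B.~Parker, \emph{Orientations for skein-valued curve counting}, arXiv:2610.41233.

\bibitem{RT} T.~Rivi\`ere and G.~Tian, \emph{The singular set of 1-1 integral currents}, Ann. of Math. 169 (2009).

\bibitem{Su} D.~Sullivan, \emph{Cycles for the dynamical study of foliated manifolds and complex manifolds}, Invent. Math. 36 (1976).

\bibitem{Ta} C.~H.~Taubes, \emph{Counting pseudo-holomorphic submanifolds in dimension 4}, J. Differential Geom. 44 (1996).

\bibitem{Tu} V.~Turaev, \emph{The Conway and Kauffman modules of a solid torus}, Zap. Nauchn. Sem. LOMI 167 (1988).

\bibitem{We} F.~Wecken, \emph{Fixpunktklassen III}, Math. Ann. 118 (1942).

\end{thebibliography}

\end{document}
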